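\documentclass[11pt]{article}
\usepackage{amsfonts, amssymb, amsthm, amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{step}{}[subsection]

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{On the exceptional set\\ of a $q$-convex space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
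\noindent In a $1$-convex space the compact subvarieties of positive
dimension fill up a compact analytic subset, Grauert's exceptional set.
We prove the corresponding statement for every $q$, for spaces embedded in
a projective space: such a $q$-convex space has only finitely many maximal
compact subvarieties of dimension $\geq q$. The same holds for the complement
of a submanifold of codimension $q$ with ample normal bundle in a projective
manifold. The proof attaches holonomic modules over the Weyl algebra to the
cohomology of the space.
\end{abstract}

\section*{Introduction}

Let $X$ be a $q$-convex complex space, in the sense of Andreotti and Grauert
\cite{AG}. By the maximum principle, all compact subvarieties of $X$ of
dimension $\geq q$ lie in one compact set. When $q=1$ their union is an
analytic subset, the exceptional set of $X$. This is due to Grauert \cite{G}
and Narasimhan \cite{N}, and an algebraic version is due to Goodman and
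Hartshorne \cite{GH}. The proofs use global functions, of which a $q$-convex
space with $q>1$ may have none but the constants.

The problem considered here is whether the exceptional set exists for $q>1$.
We show that it does for all spaces embedded in a projective space, with
arbitrary singularities (theorem \ref{finiteness}):
\begin{quote}\em
if $X$ is a $q$-convex locally closed analytic subspace of $\PP^N$, then the
union of its compact subvarieties of dimension $\geq q$ is a projective
algebraic set.
\end{quote}
This covers the $q$-convex open subsets of projective varieties, which are
the setting of the work of Andreotti and Norguet \cite{AN}. That work, and
its continuation by Norguet and Siu \cite{NS} and Barlet \cite{Ba}, deals with
the convexity of spaces of cycles. Spaces of cycles show that the union above is a
countable union of projective varieties, and the difficulty is to exclude
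infinitely many maximal subvarieties, of unbounded degrees. We do not settle
the problem for spaces which admit no projective embedding.

The same problem arises for a submanifold $Y$ of codimension $q$, with ample
normal bundle, in a projective manifold $V$. The closest earlier results that
we know concern this situation. Peternell \cite[\S 3]{P}, using the positivity
theorem of Fulton and Lazarsfeld \cite{FL}, showed that the subvarieties of
dimension $\geq q$ which miss $Y$ lie in a countable union of proper
subvarieties. Ottem \cite{Ot} showed that only finitely many prime divisors
miss $Y$, if $\dim Y>0$. We prove that all the subvarieties of dimension
$\geq q$ which miss $Y$ lie in a single closed algebraic subset, which itself
misses $Y$ (theorem \ref{ample}). This needs a separate argument, because
$V-Y$ need not be $q$-convex, by a recent example of Liu and Wan \cite{LW}.

The proof has a rigidity part and a boundedness part. We dualize the cohomology
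of the infinitesimal neighbourhoods of $X$ in $\PP^N$, and obtain modules over
the Weyl algebra. Under a polynomial bound for the cohomology these modules
are holonomic. Their generic freeness then prevents the compact subvarieties
of $X$ of dimension $\geq q$ from being Zariski dense in any variety which is not contained in $X$
(theorem \ref{rigidity}). The bound is proved in \S\ref{boundedness}. For a
$q$-convex space it is a quantitative form of the Andreotti--Grauert finiteness
theorem, and it depends on an entropy estimate which is postponed to
\S\ref{entropy}.

The use of derivations on formal cohomology goes back to Ogus \cite{Og}, and
holonomicity as a source of finiteness statements is familiar from
Lyubeznik's work on local cohomology \cite{Ly}. Polynomial bounds on $q$-convex
manifolds, under curvature assumptions, were obtained by Bouche \cite{Bo} from
holomorphic Morse inequalities.

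\section{Results on $q$-convex spaces and holonomic modules}

The ground field is $\C$. Complex spaces are second countable and may be
nonreduced. Subvarieties are closed, reduced and irreducible. By Chow's theorem,
a compact subvariety of a locally closed analytic subspace of $\PP^N$ is an
algebraic subvariety of $\PP^N$. Throughout, $q\geq 1$.

\subsection{Convexity}

A smooth real function on a complex space is \emph{strongly $q$-convex} if, in
local embeddings, it extends to a smooth function whose Levi form has at most
$q-1$ eigenvalues $\leq 0$. The space $X$ is \emph{$q$-convex} if it has a
smooth exhaustion function $\varphi$ which is strongly $q$-convex outside a
compact set $K$. It is \emph{$q$-complete} if one can take $K=\emptyset$.
We write $X_c=\{\varphi<c\}$. If $K\subset X_c$ then $X_c$ is again $q$-convex,
with exhaustion $1/(c-\varphi)$. The basic theorem is in \cite{AG}, see also
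\cite{D}.

\begin{thm}[Andreotti--Grauert]\label{AG}
Let $\FF$ be a coherent sheaf on $X$ and let $i\geq q$. Then $H^i(X,\FF)$ is
finite dimensional if $X$ is $q$-convex, and is zero if $X$ is $q$-complete.
\end{thm}

\begin{lem}[maximum principle]\label{maximum}
If $K\subset X_c$, every compact subvariety $Z\subset X$ of dimension $\geq q$
is contained in $X_c$.
\end{lem}

\begin{proof}
Suppose that $\varphi|_Z$ has its maximum at $x\notin K$. In a local embedding,
take a linear space $L$ through $x$, of codimension $\leq q-1$, on which the
Levi form is positive. Then $Z\cap L$ has positive dimension at $x$, and on it
the strictly plurisubharmonic function $\varphi$ has a local maximum. This is
impossible, so the maximum is attained in $K$.
\end{proof}

\subsection{Vanishing and growth of cohomology}\label{growth}

The next theorem is due to Siu \cite{Si} for complex spaces, see also \cite{D},
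and to Lichtenbaum for schemes, see \cite{K}.

\begin{thm}[top degree]\label{top}
Let $X$ be a complex space, or a quasi-projective scheme, of dimension $\leq w$,
and let $\FF$ be coherent. Then $H^i(X,\FF)=0$ for $i>w$. If $X$ has no compact
irreducible component of dimension $w$, then also $H^w(X,\FF)=0$.
\end{thm}

We need two facts about a coherent sheaf $\FF$ on a projective scheme of
dimension $d$. The first is Fujita's vanishing theorem \cite[1.4.35]{L}: if $L$
is an ample divisor, there is $m_0$ such that $H^p(\FF(mL+D))=0$ for all $p>0$,
all $m\geq m_0$ and all nef divisors $D$. The second is the estimate
\begin{equation}\label{poly}
h^p(\FF(a_1L_1+\cdots+a_rL_r))=O(j^d)\qquad\text{for } |a_1|,\dots,|a_r|\leq j,
\end{equation}
for fixed Cartier divisors $L_1,\dots,L_r$. It follows by induction on $d$: write
each $L_\nu$ as a difference of general very ample divisors, and observe that
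changing $a_\nu$ by $1$ changes $h^p$ by $O(j^{d-1})$.

\subsection{Holonomic modules}

Let $S=\C[x_0,\dots,x_N]$, and let $A$ be the Weyl algebra generated by the
$x_a$ and the $\partial_a=\partial/\partial x_a$. The following criterion is due
to Bernstein \cite{Be}, see \cite[Ch.~1, \S5]{Bj}. Finite generation is part of
its conclusion.

\begin{thm}\label{bernstein}
Let $M$ be a left $A$-module which is an increasing union of subspaces $F_j$,
with $x_aF_j\subset F_{j+1}$ and $\partial_aF_j\subset F_{j+1}$. If
$\dim F_j=O(j^{N+1})$, then $M$ is holonomic.
\end{thm}

Two further standard results are in \cite[Ch.~3]{HTT}. Derived inverse images
under morphisms of smooth algebraic varieties preserve bounded complexes of
$D$-modules with holonomic cohomology. A holonomic $D$-module is locally free of
finite rank over the structure sheaf on some dense Zariski open subset. We use
them in the following form.

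\begin{cor}[generic freeness]\label{free}
Let $M$ be a complex of $A$-modules whose cohomology modules are holonomic and
almost all zero. Let $\pp\subset S$ be a prime ideal and $R=S/\pp$. There is
$f\in S-\pp$ such that $R_f$ is regular and every $\Ext^t_S(R,M)_f$ is a finitely
generated projective $R_f$-module.
\end{cor}

\begin{proof}
Choose $f$ so that $R_f$ is regular and $\pp_f$ is generated by a regular
sequence, of length $c$ say. The Koszul complex gives
$$\RHom_S(R,M)_f\simeq (R_f\otimes^{\mathbf L}_S M)[-c].$$
Up to the shift, this is the complex of $R_f$-modules underlying the derived
inverse image of $M$ on $\operatorname{Spec}R_f$. Its finitely many nonzero
cohomology modules are therefore holonomic. They become locally free of finite
rank when $f$ is replaced by a suitable multiple.
\end{proof}

\section{Rigidity}

In this section convexity plays no role, and is replaced by a numerical
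condition on cohomology.

\subsection{The rigidity theorem}

Let $X\subset\PP^N$ be a reduced locally closed subspace of one of two kinds:
\begin{itemize}
\item \emph{algebraic}, with the Zariski topology and algebraic sheaves;
\item \emph{analytic}, with the classical topology and analytic sheaves. In this
case we require $X$ to be a relatively compact open subset of some locally closed
analytic subspace of $\PP^N$.
\end{itemize}
Let $\OO$ be the restriction to $X$, as a sheaf of rings, of the structure sheaf
of $\PP^N$. Let $I\subset\OO$ be the ideal of $X$. For $j\geq1$ define
$$b^i_X(j)=\sum_{l=0}^{j}\ \sum_{k=-j}^{j}\dim H^i\big(X,(I^l/I^{l+1})(k)\big).$$
We say that $X$ is \emph{$q$-bounded} if $b^i_X(j)=O(j^{N+1})$ for every
$i\geq q$.

\begin{thm}\label{rigidity}
Assume that $X$ is $q$-bounded. Let $W$ be a subvariety of $\PP^N$ which is not
contained in $X$. Then the union of the projective subvarieties of dimension
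$\geq q$ contained in $W\cap X$ is not Zariski dense in $W$.
\end{thm}

\subsection{Proof of the rigidity theorem}

\begin{step}\label{complex}
\emph{A complex of modules over the Weyl algebra.}
For a sheaf $\FF$ of vector spaces on $X$, let $C^\bullet(\FF)$ be the complex of
global sections of its Godement resolution. This is an exact functor, defined on
all $\C$-linear maps of sheaves. We write ${}^\vee$ for the full algebraic dual,
and put
$$B=\bigoplus_{k\in\mathbb Z}\ \varinjlim_m\ C^\bullet\big((\OO/I^m)(-k)\big)^\vee,$$
with the dual of $C^i$ placed in degree $-i$. Its cohomology is
$$H^{-i}(B)=\bigoplus_{k}\ \varinjlim_m\ H^i\big(X,(\OO/I^m)(-k)\big)^\vee,$$
which vanishes unless $0\leq i\leq N$, by theorem \ref{top}.

Local sections of $\OO(k)$ are homogeneous functions of degree $k$ in
$x_0,\dots,x_N$. By the Leibniz rule there are $\C$-linear maps of sheaves
\begin{align*}
x_a&:(\OO/I^m)(k)\longrightarrow(\OO/I^m)(k+1),\\
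\partial_a&:(\OO/I^{m+1})(k)\longrightarrow(\OO/I^m)(k-1).
\end{align*}
Let $x_a$ act on $B$ by the transpose of the first map, and $\partial_a$ by
minus the transpose of the second. The commutation relations hold in the direct
limit, and $B$ becomes a complex of left $A$-modules.

Let $F_j\subset H^{-i}(B)$ be the image of
$$\bigoplus_{|k|\leq j}H^i\big(X,(\OO/I^j)(-k)\big)^\vee.$$
These subspaces increase and exhaust the module, and $x_a$, $\partial_a$ send
$F_j$ into $F_{j+1}$. Filtering $\OO/I^j$ by the powers of $I$ gives
$\dim F_j\leq b^i_X(j)$. By theorem \ref{bernstein},
\begin{center}
\emph{the module $H^{-i}(B)$ is holonomic for every $i\geq q$.}
\end{center}
\end{step}

\begin{step}\label{restriction}
\emph{The modules attached to a subvariety.}
Let $W\subset\PP^N$ be any subvariety, with homogeneous ideal $\pp$, and let
$R=S/\pp$. Define
$$M^i(W)=\Ext_S^{-i}(R,B).$$
We claim that there is an isomorphism of $S$-modules
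\begin{equation}\label{formula}
M^i(W)\simeq\bigoplus_k\ \varinjlim_m\ H^i\big(X,\OO_W(-k)\otimes\OO/I^m\big)^\vee .
\end{equation}

Take a finite graded free resolution $P_\bullet\to R$, and let
$\mathcal P_\bullet$ be the associated locally free resolution of $\OO_W$,
restricted to $X$. By the definition of $B$,
$$\Hom_S(P_\bullet,B)=\bigoplus_k\ \varinjlim_m\
C^\bullet\big(\mathcal P_\bullet(-k)\otimes\OO/I^m\big)^\vee .$$
The homology sheaves of $\mathcal P_\bullet\otimes\OO/I^m$ are the
$\mathcal Tor_p(\OO_W,\OO/I^m)$. Apply the Artin--Rees lemma to the images of the
differentials of $\mathcal P_\bullet$. It gives an integer $e$ such that the maps
$$\mathcal Tor_p(\OO_W,\OO/I^{m+e})\longrightarrow\mathcal Tor_p(\OO_W,\OO/I^m)$$
vanish for all $m$ and all $p>0$. In the algebraic case we use here a finite
affine covering. In the analytic case we cover the compact closure of $X$ by the
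interiors of finitely many closed polydiscs near which $I$ is defined and coherent; the ring
of germs of holomorphic functions along a closed polydisc is noetherian
\cite{Fr}. Hence in the hypercohomology spectral sequence all the terms with
$p>0$ disappear after dualizing and passing to the direct limit. The terms with
$p=0$ give (\ref{formula}).
\end{step}

\begin{step}\label{dichotomy}
\emph{The top degree.}
Let $w=\dim W$. The module $M^w(W)$ detects whether $W$ lies in $X$:
\begin{enumerate}
\item if $W\subset X$, then $M^w(W)_{\pp}\neq0$;
\item if $W\not\subset X$, then $M^w(W)=0$.
\end{enumerate}

In the first case $I\OO_W=0$. By (\ref{formula}), Serre duality and, in the analytic
setting, GAGA, we get
$$M^w(W)\simeq\bigoplus_kH^w(W,\OO_W(-k))^\vee\simeq\bigoplus_kH^0(W,\omega_W(k)).$$
The dualizing sheaf $\omega_W$ has generic rank one, so this is not a torsion
$R$-module.

In the second case $W\cap X$ has no compact irreducible component of dimension
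$w$, since such a component would be $W$ itself. The sheaves in (\ref{formula})
are coherent on thickenings of $W\cap X$, and theorem \ref{top} applies.
\end{step}

\begin{step}
\emph{End of the proof.}
Let $W\not\subset X$, with $\pp$, $R$, $w$ as above. The truncation
$\tau_{\leq-q}B$ has holonomic cohomology, by \ref{complex}. The cone of
$\tau_{\leq-q}B\to B$ has cohomology only in degrees $>-q$, so that
$$M^i(W)=\Ext_S^{-i}(R,\tau_{\leq-q}B)\qquad\text{for } i\geq q.$$
By corollary \ref{free} there is $f\in S-\pp$ such that $R_f$ is regular and
$M^i(W)_f$ is finitely generated and projective for all $i\geq q$.

Let $Z\subset W\cap X$ be a projective subvariety of dimension $z\geq q$, with
homogeneous ideal $\qq\supset\pp$. We show that $f\in\qq$. Suppose the contrary.
The adjunction
$$\RHom_S(S/\qq,B)\simeq\RHom_R\big(S/\qq,\RHom_S(R,B)\big)$$
gives a spectral sequence
$$\Ext^p_R\big(S/\qq,M^i(W)\big)\ \Longrightarrow\ M^{i-p}(Z).$$
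We localize it at $\qq$. The terms which contribute to $M^z(Z)_\qq$ have
$i=z+p\geq q$. For these, $M^i(W)_\qq$ is a free module over the regular local
ring $R_\qq$, which has dimension $w-z$. So they vanish, except possibly for
$p=w-z$. The remaining term has $i=w$, and vanishes by \ref{dichotomy}(2).
Therefore $M^z(Z)_\qq=0$, in contradiction with \ref{dichotomy}(1) applied to
$Z$.

Thus $f$ belongs to the ideals of all the subvarieties $Z$. The intersection of
these homogeneous ideals is strictly larger than $\pp$, and the theorem follows.
\qed
\end{step}

\section{Boundedness}\label{boundedness}

We now verify the hypothesis of theorem \ref{rigidity} in the two situations of
the introduction.

\subsection{Bound for a $q$-convex space}

\begin{prop}\label{boundconvex}
Let $X\subset\PP^N$ be a reduced locally closed analytic subspace, with an
exhaustion $\varphi$ which is strongly $q$-convex outside the compact set $K$.
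If $K\subset X_c$, then $X_c$ is $q$-bounded.
\end{prop}

We run the bumping argument of \cite{AG} for all the sheaves
$(I^l/I^{l+1})(k)$ at once, so that the constants furnished by the open mapping
theorem are under control. We use the following property of a Fr\'echet space,
for an integer $d\geq0$.
\begin{itemize}
\item[$(E_d)$] For every continuous seminorm $p$ there are a continuous seminorm
$p'$ and a constant $C$ such that, for every $t\geq1$, the set $\{p'\leq1\}$ can be
covered by at most $\exp(Ct^{d+1})$ sets of $p$-diameter $\leq e^{-t}$.
\end{itemize}
By lemma \ref{entropylemma} below, it holds for the spaces of \v Cech cocycles of
the structure sheaf on a complex space of dimension $\leq d$. The proof of the
proposition occupies the next five paragraphs. Fix $i\geq q$.

\begin{step}
\emph{The normal cone.}
Let $\pi:\Gamma\to X$ be the analytic spectrum of the algebra
$$\bigoplus_{l\geq0}\ \bigoplus_{k\in\mathbb Z}\ (I^l/I^{l+1})(k).$$
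This is the normal cone, in $\C^{N+1}-\{0\}$, of the preimage of $X$. In
particular $\dim\Gamma=N+1$. The torus $\T=(\C^*)^2$ acts on $\Gamma$ over $X$,
and the holomorphic functions of weight $(l,k)$ on $\pi^{-1}U$ are the sections of
$(I^l/I^{l+1})(k)$ on $U$.

Call an open set $U\subset X$ \emph{small} if it is Stein, $\OO(1)$ is trivial on
$U$, and $I/I^2$ is generated on $U$ by finitely many sections. Then $\pi^{-1}U$ is
a closed subspace of some $U\times\C^*\times\C^r$, hence Stein. We denote the
coordinates on the last two factors by $u$ and $v$. The torus acts by scaling
$u$ and $v$.
\end{step}

\begin{step}\label{bump}
\emph{Extension of classes.}
There is $c'>c$ such that the restriction
$$H^i(\pi^{-1}X_{c'},\OO_\Gamma)\longrightarrow H^i(\pi^{-1}X_c,\OO_\Gamma)$$
is surjective.

To see this, cover $\{\varphi=c\}$ by small open sets $U_1,\dots,U_s$, relatively
compact in $X-K$. Choose smooth functions $\theta_a\geq0$ with compact support in
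$U_a$, whose sum is positive on $\{\varphi=c\}$. For small $\varepsilon>0$ the
functions $\varphi_a=\varphi-\varepsilon(\theta_1+\dots+\theta_a)$ are strongly
$q$-convex outside $K$. Put $D_a=\{\varphi_a<c\}$. Then $D_0=X_c$, and $D_s$
contains $\{\varphi\leq c\}$, hence some $X_{c'}$ with $c'>c$.

The set $D_a$ is the union of $D_{a-1}$ and $D_a\cap U_a$, whose intersection is
$D_{a-1}\cap U_a$. If $\psi$ is a strictly plurisubharmonic exhaustion of $U_a$,
then
$$\frac1{c-\varphi_{a-1}}+\psi+|u|^2+|u|^{-2}+|v|^2$$
is a strongly $q$-convex exhaustion of $\pi^{-1}(D_{a-1}\cap U_a)$. So $H^i$
vanishes on this space, by theorem \ref{AG}. By the Mayer--Vietoris sequence, every
class of degree $i$ on $\pi^{-1}D_{a-1}$ extends to $\pi^{-1}D_a$, as required.
\end{step}

\begin{step}\label{cocycles}
\emph{Spaces of cocycles.}
Choose finitely many open sets $V'_a\Subset V_a\subset X_{c'}$ such that the $V_a$ are
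small and the $V'_a$ cover $\{\varphi\leq c\}$. Choose a countable Stein covering
$\mathcal U$ of $X_c$ which refines $\{V'_a\}$. Let $\ZZ$ be the Fr\'echet space of
$i$-cocycles of $\OO_\Gamma$ for $\{\pi^{-1}V_a\}$. Let $\ZZ^0$ and $\mathcal C^0$
be the Fr\'echet spaces of $i$-cocycles and of $(i-1)$-cochains for
$\pi^{-1}\mathcal U$, and let $r:\ZZ\to\ZZ^0$ be the refinement map. By Leray's theorem and
\ref{bump}, the map
\begin{equation}\label{open}
r+\delta:\ \ZZ\oplus\mathcal C^0\longrightarrow\ZZ^0
\end{equation}
is surjective, hence open.

The torus acts on these spaces, and the maps are equivariant. A subscript $j$ will
denote the sum of the weight spaces with $0\leq l\leq j$ and $|k|\leq j$. There are
at most $6j^2$ such weights. The projection on a weight space is an average over
the compact torus $\T_0\subset\T$, so it does not increase any $\T_0$-invariant
continuous seminorm. Every continuous seminorm is dominated by an invariant one.
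We have
$$H_j:=\ZZ^0_j/\delta\mathcal C^0_j=
\bigoplus_{l=0}^j\ \bigoplus_{k=-j}^j H^i\big(X_c,(I^l/I^{l+1})(k)\big).$$
This space has dimension $b^i_{X_c}(j)$, which is finite by theorem \ref{AG}. Hence
$\delta\mathcal C^0_j$ is closed, and $\ZZ^0_j\to H_j$ is continuous for the usual
topology of $H_j$. By (\ref{open}), $r$ induces a surjection $\rho:\ZZ_j\to H_j$.
\end{step}

\begin{step}
\emph{A norm on cohomology.}
There is a continuous seminorm $p$ on $\ZZ$ with this property: for every continuous
seminorm $\sigma$ on $\ZZ^0$ there is a constant $C_\sigma$ such that
\begin{equation}\label{compare}
\sigma(r\xi)\leq e^{C_\sigma j}\,p(\xi)\qquad\text{for all } j\geq1,\ \xi\in\ZZ_j.
\end{equation}

For a multi-index $\alpha$ let $V'_\alpha\Subset V_\alpha$ be the corresponding
intersections. Let $\Omega_\alpha\subset\pi^{-1}V'_\alpha$ be the open set defined by
$1/2<|u|<2$ and $|v|<1$. It is relatively compact in $\pi^{-1}V_\alpha$, and its
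$\T$-translates cover $\pi^{-1}V'_\alpha$. By Montel's theorem for coherent sheaves,
the restriction $\OO_\Gamma(\pi^{-1}V_\alpha)\to\OO_\Gamma(\Omega_\alpha)$ is a
compact operator, so it maps some neighbourhood of $0$ to a bounded set. Hence there
is one continuous seminorm $p$ on $\ZZ$ such that every continuous seminorm of every
restriction $\xi_\alpha|_{\Omega_\alpha}$ is at most a constant times $p(\xi)$. We
take $p$ to be $\T_0$-invariant.

The map $r$ factors through the spaces $\OO_\Gamma(\pi^{-1}V'_\alpha)$, whose
topologies are induced by the restrictions to the translates of $\Omega_\alpha$. So
for a given $\sigma$ there are finitely many $g_\nu\in\T$ and a constant $C$ with
$$\sigma(r\xi)\leq C\sum_\nu p(g_\nu^*\xi)\qquad\text{for all }\xi\in\ZZ.$$
An element $\xi\in\ZZ_j$ has at most $6j^2$ weight components, each of $p$-seminorm
at most $p(\xi)$. On each of them $g_\nu$ acts by a scalar of modulus $e^{O(j)}$.
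This proves (\ref{compare}).

In particular, for fixed $j$, the map $\rho$ is continuous with respect to $p$
alone. Therefore
$$\|h\|=\inf\{p(\xi):\xi\in\ZZ_j,\ \rho(\xi)=h\}$$
is a norm on $H_j$.
\end{step}

\begin{step}
\emph{Counting.}
Let $p'$ be the seminorm associated with $p$ by the property $(E_{N+1})$ of $\ZZ$.
Enlarging it, we may take it to be $\T_0$-invariant. Since (\ref{open}) is open, there is
a continuous seminorm $\sigma$ on $\ZZ^0$ such that every $\zeta$ with
$\sigma(\zeta)<1$ is cohomologous to some $r\xi'$ with $p'(\xi')\leq1$. If
$\zeta\in\ZZ^0_j$, we may project $\xi'$ to $\ZZ_j$, and then $p'(\xi')\leq6j^2$.
Together with (\ref{compare}), this gives a constant $C_1\geq1$, independent of $j$,
such that
$$\{h\in H_j:\|h\|<1\}\ \subset\ \rho\big(\{\xi\in\ZZ_j:p'(\xi)\leq e^{C_1j}\}\big).$$

Apply $(E_{N+1})$ with $t=2C_1j$. It follows that the unit ball of $H_j$ is covered by
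at most $\exp(C(2C_1j)^{N+2})$ closed balls of radius $e^{-C_1j}$. Comparing volumes,
we find
$$2\dim H_j\cdot C_1j\ \leq\ C(2C_1j)^{N+2}.$$
So $b^i_{X_c}(j)=\dim H_j=O(j^{N+1})$, which proves proposition \ref{boundconvex}.
\qed
\end{step}

\subsection{Bound for the complement of a subvariety}

The next statement makes quantitative a finiteness theorem of Hartshorne
\cite[Ch.~III]{H}.

\begin{prop}\label{boundample}
Let $V\subset\PP^N$ be a smooth projective variety of dimension $n<N$. Let
$Y\subset V$ be a closed local complete intersection of pure codimension $q$, with
ample normal bundle $\NN$. Then the algebraic variety $X=V-Y$ is $q$-bounded.
\end{prop}

\begin{proof}
Let $\GG$ be the conormal bundle of $V$ in $\PP^N$, and put $\FF=(\Sym^l\GG)(k)$. It
is enough to show that $h^i(X,\FF)=O(j^{N-1})$ for $i\geq q$, uniformly for
$0\leq l\leq j$ and $|k|\leq j$.

The local cohomology sheaves $\mathcal H^a_Y(\FF)$ vanish for $a\neq q$. The sheaf
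$\mathcal H^q_Y(\FF)$ is an increasing union of coherent subsheaves, with successive
quotients $\Sym^m\NN\otimes\det\NN\otimes\FF$ for $m\geq0$. With $p=i+1-q\geq1$, the
exact sequence of local cohomology gives
\begin{equation}\label{local}
h^i(X,\FF)\leq h^i(V,\FF)+\sum_{m\geq0}h^p(Y,\Sym^m\NN\otimes\det\NN\otimes\FF).
\end{equation}
The first term is $O(j^{N-1})$, by (\ref{poly}) applied to the bundle of rank one
quotients $\PP(\GG)$, which has dimension $N-1$.

The other terms are computed on $\Pi=\PP(\NN)\times_Y\PP(\GG|_Y)$, which has
dimension $N-2$. If $\xi$ and $\zeta$ are the two tautological classes and $H$ is
the hyperplane class, the $m$-th term is
$$h^p\big(\Pi,\ \det\NN\otimes\OO_\Pi(m\xi+l\zeta+kH)\big).$$
Since $\xi$ is ample on $\PP(\NN)$, there is an integer $a>0$ such that $a\xi\pm H$
are nef and $a\xi+\zeta$ is ample on $\Pi$. By Fujita's theorem on $\Pi$, there is
$l_0$ such that the term vanishes when $l\geq l_0$ and $m\geq al+a|k|$. Now apply
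Fujita's theorem on $\PP(\NN)$ to the finitely many sheaves
$\det\NN\otimes\Sym^l\GG$ with $l<l_0$. It gives $m_0$ such that the term vanishes
when $l<l_0$ and $m\geq m_0+a|k|$.

Hence only the terms with $m<2aj+m_0$ contribute to (\ref{local}). Each of them is
$O(j^{N-2})$ by (\ref{poly}), and their sum is $O(j^{N-1})$.
\end{proof}

\section{Finiteness}

\begin{thm}\label{finiteness}
Let $X$ be a $q$-convex complex space, isomorphic to a locally closed analytic
subspace of a projective space. The union $E_q(X)$ of all the compact subvarieties of
$X$ of dimension $\geq q$ is a compact analytic subset of $X$. Equivalently, only
finitely many of these subvarieties are maximal for inclusion.
\end{thm}

We call $E_q(X)$ the \emph{exceptional set} of $X$. For $q=1$ it is the exceptional
set of Grauert.

\subsection{Proof of the finiteness theorem}

\begin{prop}\label{union}
Let $X\subset\PP^N$ be $q$-bounded, algebraic or analytic. The union of the projective
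subvarieties of dimension $\geq q$ contained in $X$ is Zariski closed in $\PP^N$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the set of these subvarieties. Let $E$ be the Zariski closure of
their union, and let $W$ be an irreducible component of $E$. Every member of
$\mathcal S$ lies in some component of $E$. So the members which lie in $W$ have dense
union in $W$, for otherwise the closure would be smaller than $E$. In particular
$\dim W\geq q$. By theorem \ref{rigidity} we have $W\subset X$. Thus each of the
finitely many components of $E$ belongs to $\mathcal S$.
\end{proof}

To prove theorem \ref{finiteness} we may assume that $X$ is reduced. Choose $c$ with
$K\subset X_c$. By lemma \ref{maximum}, the compact subvarieties of dimension $\geq q$
of $X$ and of $X_c$ are the same. The space $X_c$ is $q$-bounded by proposition
\ref{boundconvex}, and proposition \ref{union} gives the result. \qed

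\subsection{Subvarieties with ample normal bundle}

\begin{thm}\label{ample}
Let $V$ be a smooth projective variety. Let $Y\subset V$ be a closed local complete
intersection of pure codimension $q$, with ample normal bundle. There is a closed
algebraic subset $E\subset V$, disjoint from $Y$, such that a subvariety $Z\subset V$
of dimension $\geq q$ meets $Y$ if and only if $Z\not\subset E$.
\end{thm}

\begin{proof}
Embed $V$ in $\PP^N$ with $N>\dim V$, and apply propositions \ref{boundample} and
\ref{union} to $V-Y$.
\end{proof}

No assumption is made on the singularities of $Z$ or on its normal sheaf. When
$\dim Y>0$, the prime divisors which miss $Y$ are components of $E$. So we recover the
finiteness statement of \cite{Ot}, though not its bound in terms of the Picard number.

\begin{cor}
In the same situation, $Y\cdot Z>0$ for every subvariety $Z\not\subset E$ of dimension
$q$.
\end{cor}

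\begin{proof}
By the theorem, $Z$ meets $Y$. By \cite{FL}, a local complete intersection with ample
normal bundle has positive intersection number with every subvariety of complementary
dimension which meets it.
\end{proof}

\begin{rem}
Suppose that $V$ and $Y$ are defined over a subfield $k\subset\C$. The set $E$ produced
by the proof is the union of all the subvarieties of dimension $\geq q$ which miss $Y$.
It is invariant under $\operatorname{Aut}(\C/k)$, hence defined over $k$. So the
theorem holds as stated over $\overline{\mathbb Q}$, where a countable union of proper
subvarieties may contain every point.
\end{rem}

\subsection{Examples}

The space $\PP^{q-1}\times\C$ is $q$-complete and is covered by compact subvarieties of
dimension $q-1$. So the bound on the dimension in theorem \ref{finiteness} cannot be
lowered. A linear subspace of codimension $q$ in a projective space shows the same for
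theorem \ref{ample}. The space $\PP^q\times\C$ has a plurisubharmonic exhaustion, so the
strictness of the convexity is needed too.

Unlike the case $q=1$, the exceptional set need not come from a Remmert reduction. Let
$L$ be a line bundle with $L^2<0$ on an abelian surface, with a metric of translation
invariant curvature, and let $X$ be the total space of $L$. Outside the zero section,
the Levi form of the squared norm has two positive eigenvalues. So $X$ is a
quasi-projective $2$-convex threefold. No power $L^k$ with $k\neq0$ has a nonzero
section. It follows that $E_2(X)$ is the zero section, and that all holomorphic
functions on a connected neighbourhood of it are constant.

\section{Remarks on the entropy of spaces of holomorphic functions}\label{entropy}

It remains to establish the property $(E_d)$ used for proposition \ref{boundconvex}.
For a polydisc it is a classical estimate, see \cite{KT}. We give the reduction to that
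case, because the normal cone to which it was applied is in general singular and
nonreduced.

\begin{lem}\label{entropylemma}
Let $\Gamma$ be a complex space of dimension $\leq d$. The Fr\'echet space
$\OO_\Gamma(\Gamma)$ has property $(E_d)$. So does the space of $i$-cocycles of
$\OO_\Gamma$ for any countable family of open subsets.
\end{lem}

\begin{proof}
The property passes to closed subspaces. It passes to images under continuous
surjections of Fr\'echet spaces, since these are open. It passes to countable products,
since a continuous seminorm on a product is dominated by a sum of continuous seminorms
on finitely many factors.

Consider first the unit polydisc $\Delta\subset\C^e$, with $e\leq d$. We may assume
that $p$ is the supremum on the polydisc of radius $s<1$. Let $p'$ be the supremum on
the polydisc of radius $s'$, where $s<s'<1$. If $f=\sum a_\nu z^\nu$ and $p'(f)\leq1$,
then $|a_\nu|s'^{|\nu|}\leq1$. So, for a suitable constant $C_0$, the terms with
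$|\nu|>C_0t$ contribute at most $e^{-t}/4$ to $p$. There remain $O(t^e)$ numbers
$a_\nu s'^{|\nu|}$ in the unit disc, and it is enough to prescribe each of them up to
an error $e^{-O(t)}$. This leaves $\exp(O(t^{e+1}))$ possibilities, which proves
$(E_d)$ for $\OO(\Delta)$.

Every point of $\Gamma$ has an open neighbourhood $U$ with a finite map $g:U\to\Delta$
to a polydisc of dimension $\leq d$. The sheaf $g_*\OO_U$ is coherent, and after
shrinking $\Delta$ it is a quotient of some $\OO_\Delta^r$. By Cartan's theorem B we
get a continuous surjection $\OO(\Delta)^r\to\OO_\Gamma(U)$. So $\OO_\Gamma(U)$ has
property $(E_d)$.

Finally, $\OO_\Gamma(\Gamma)$ is a closed subspace of a countable product of such
spaces. The same applies to every open subset of $\Gamma$, and a space of cocycles is a
closed subspace of a countable product of spaces of sections.
\end{proof}

\end{document}
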